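\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\U}{\mathbb{U}}
\newcommand{\HH}{\mathbb{H}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\e}{\varepsilon}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\fx}{\mathfrak{x}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\numberwithin{equation}{section}

\title{The Edge of $\beta$-Jacobi Product Processes and its Universality}
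\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $\beta>0$, we prove that the right edge of the $\beta$-Jacobi product process converges to a line ensemble when the number of factors grows linearly with the number of particles. The limit depends only on $\beta$. It converges to the Airy$_\beta$ line ensemble at short times and to independent Brownian motions at long times. This proves a conjecture of Ahn. The same limit governs products of orthogonally, unitarily or symplectically invariant matrices. For products of real or complex matrices with i.i.d.\ standardized entries $\xi$, we show that convergence as a line ensemble holds if and only if $x^3\,\P(|\xi|>x)\to0$.
\end{abstract}

\maketitle

\section{Introduction}

Let $X_1,X_2,\ldots$ be independent $N\times N$ random matrices over $\F_\beta$, which stands for the reals, complex numbers or quaternions when $\beta=1,2,4$. Write $\by^{(T)}=(y_1^{(T)}\ge\cdots\ge y_N^{(T)})$ for the squared singular values of
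\begin{equation}\label{eq:product}
Y_T:=X_T\cdots X_1 .
\end{equation}
For truncations of Haar distributed matrices, Ahn \cite{Ahn1} extended the Markov chain $(\by^{(T)})$ to all $\beta>0$. The extension is called the \emph{$\beta$-Jacobi product process}. Its parameters are reals $\alpha_T>0$ and integers $M_T\ge1$. Put
\[ \theta:=\beta/2,\qquad A_T:=N+\alpha_T-1,\qquad B_T:=A_T+M_T .\]
The chain starts from $\by^{(0)}=(1,\ldots,1)$, and its transition kernel is the unique probability kernel on ordered vectors in $[0,1]^N$ such that
\begin{equation}\label{eq:kernel}
\E\bigl[J_\kappa(\by^{(T)};\theta)\mid\by^{(T-1)}\bigr]=J_\kappa(\by^{(T-1)};\theta)\prod_{\square\in\kappa}\frac{A_T+c(\square)}{B_T+c(\square)} .
\end{equation}
Here $J_\kappa$ is the Jack polynomial of a partition $\kappa$ with at most $N$ rows, and $c(\square):=(j-1)/\theta-(i-1)$ for the box in row $i$ and column $j$. This is \cite[Proposition 3.9]{Ahn1}, with the ratio of Gamma functions there written as a product over boxes.

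We study the largest particles in the critical regime $T\asymp N$. For $\beta=2$ this regime is well understood. Akemann--Burda--Kieburg \cite{ABK} and Liu--Wang--Wang \cite{LWW} found the limit at a fixed time for Ginibre factors. Ahn obtained the limit jointly in time, for Jacobi factors in \cite{Ahn1} and for unitarily invariant factors with bounded condition number in \cite{Ahn2}. Assiotis--Mirsajjadi \cite{AM} realized it as a Feller process.

For $\beta\ne2$, the limits of the integer moments were computed in \cite[Theorem 1.8]{Ahn1}. They imply tightness, but they grow too quickly to identify a limit. Ahn conjectured that a universal limit exists for every $\beta$, that it tends to the Airy$_\beta$ point process at short times, and that it becomes Gaussian at long times. For real Ginibre factors, Hanin--Paouris \cite{HP} have since treated $T\gg N$, and Liu--Zou \cite{LZ} have treated $T\ll N$. To our knowledge, convergence in the critical regime was not known for any $\beta\neq2$; see the discussion in \cite[Section 1.1]{LZ}. In this article we prove all three parts of the conjecture, and we show that the limit is universal well beyond the Jacobi ensembles.

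\subsection{Local Fluctuations for Arbitrary $\beta$}
In each of our models, the $T$th factor advances a clock by an amount $h_T\ge0$, which may depend on $N$. Set
\[ \gamma_T:=h_1+\cdots+h_T,\qquad T(t):=\max\{T:\gamma_T\le t\}. \]
We always assume $\sum_T h_T=\infty$. This costs nothing, since factors beyond the last time of interest can be replaced. We say that a family of curves indexed by $i\ge1$ converges \emph{as a line ensemble} if any finite number of them converge jointly in distribution, uniformly on compact time intervals. Time ranges over $(0,\infty)$ unless stated otherwise.

\begin{theorem}[Edge Fluctuations]\label{thm:jacobi}
For every $\beta>0$ there are random continuous functions $\fx_1(t)\ge\fx_2(t)\ge\cdots$ of $t>0$, with a law depending only on $\beta$, such that the following holds. Let $(\by^{(T)})$ be the $\beta$-Jacobi product process with arbitrary parameters $\alpha_T(N),M_T(N)$. Put $h_T=1/A_T-1/B_T$ and
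\[ x_i^{(T)}:=\frac{y_i^{(T)}}N\prod_{\tau=1}^T\frac{B_\tau}{A_\tau}. \]
Then $\log x_i^{(T(t))}\to\fx_i(t)$ as a line ensemble as $N\to\infty$. Moreover, if $\gamma_{T_j}\to t_j>0$ and $k_j$ are positive integers for $1\le j\le m$, then
\begin{equation}\label{eq:moments}
\E\prod_{j=1}^m\sum_{i=1}^N\bigl(x_i^{(T_j)}\bigr)^{k_j}\longrightarrow\E\prod_{j=1}^m\sum_{i=1}^\infty e^{k_j\fx_i(t_j)} .
\end{equation}
\end{theorem}

Thus the limiting moments of \cite{Ahn1} are Laplace transforms of $\fx$. The lower bounds on $\alpha_T$ and $M_T/N$ assumed there are not needed. The next two theorems identify the two ends of the interpolation.

\begin{theorem}[Short Times]\label{thm:airy}
Let $\beta>0$ and $\e=2^{-1/3}t^{2/3}$. As $t\to0$, the curves
\[ u\longmapsto\e^{-1}\Bigl(\fx_i(t+\e^2u)-1-\log(t+\e^2u)\Bigr) \]
converge as a line ensemble on $\R$ to the Airy$_\beta$ line ensemble of \cite{GXZ,HZ}, normalized as in \cite{HZ}. In particular, $\e^{-1}(\fx_i(t)-1-\log t)$, $i\geq1$, converges to the Airy$_\beta$ point process.
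\end{theorem}

\begin{theorem}[Long Times]\label{thm:gauss}
Let $\beta>0$. Almost surely $\fx_i(t)/t\to-(i-1+1/\beta)$ as $t\to\infty$, for every $i$. As $R\to\infty$, the curves
\[ t\longmapsto\sqrt{\frac{\beta}{2R}}\,\Bigl(\fx_i(Rt)+(i-1+1/\beta)Rt\Bigr) \]
converge as a line ensemble to independent standard Brownian motions.
\end{theorem}

In these two theorems the limit $N\to\infty$ is taken first. We do not address the simultaneous limits $T/N\to0$ and $T/N\to\infty$.

\subsection{Universality}
It was conjectured in \cite{Ahn2} that the $\beta=2$ statistics persist for complex matrices with i.i.d.\ entries. For a single fixed vector $v$, the asymptotic normality of $\log|Y_Tv|$ for real i.i.d.\ entries is due to Hanin--Nica \cite{HN}. We prove the conjecture at the edge, together with its real analogue, and find the exact tail condition.

\begin{theorem}[Independent Entries]\label{thm:iid}
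Let $\xi$ be a real or complex random variable with $\E\xi=0$ and $\E|\xi|^2=1$. Put $\beta=1$ if $|\E\xi^2|=1$, and $\beta=2$ otherwise. Suppose that the entries of the factors in \eqref{eq:product} are independent copies of $\xi$. Then
\[ \log\Bigl(N^{-\lfloor Nt\rfloor-1}\,y_i^{(\lfloor Nt\rfloor)}\Bigr)\longrightarrow\fx_i(t) \]
as a line ensemble if and only if
\begin{equation}\label{eq:tail}
\lim_{x\to\infty}x^3\,\P(|\xi|>x)=0 .
\end{equation}
\end{theorem}

Condition \eqref{eq:tail} is the counterpart of the criterion $x^4\P(|\xi|>x)\to0$ of Lee--Yin \cite{LY} for the Tracy--Widom law in Wigner matrices. Its necessity refers to convergence of paths, and we make no such claim for a single time.

Let $\U_\beta(N)$ be the orthogonal, unitary or symplectic group, and let $\|\cdot\|$ be the operator norm.

\begin{theorem}[Invariant Factors]\label{thm:invariant}
Let $\beta\in\{1,2,4\}$. Suppose that the factors in \eqref{eq:product} are almost surely nonzero and have right $\U_\beta(N)$-invariant laws. Put
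\[ s_T:=N^{-1}\tr X_T^*X_T,\qquad H_T:=s_T^{-1}X_T^*X_T-I,\qquad h_T:=N^{-2}\tr H_T^2 . \]
If $N^{-3/2}\sum_{T\le T(t)+1}\|H_T\|^3\to0$ in probability for every $t$, then
\[ \log\frac{y_i^{(T(t))}}{N s_1\cdots s_{T(t)}}\longrightarrow\fx_i(t) \]
as a line ensemble.
\end{theorem}

For $\beta=2$ this strengthens the main theorem of \cite{Ahn2}: the factors may be singular, their norms may grow, and the convergence holds for paths.

\subsection{Method}
We identify the limit through a martingale problem on a part of the Thoma cone. This is the state space used for $\beta=2$ in \cite{AM}, and writing a generator on such a space in terms of symmetric functions goes back to Borodin and Olshanski; see \cite{BO}. On finitely many particles, our generator is that of
\[ dx_i=\theta^{-1/2}x_i\,dW_i+\sum_{j\ne i}\frac{x_ix_j}{x_i-x_j}\,dt , \]
a Heckman--Opdam process in exponential coordinates. For $\beta=1$, this finite system is known to describe a Gaussian product applied to a fixed number of vectors; see \cite{LDNR}.

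The main observation is that the process is dual to itself with respect to the Cauchy kernel $\prod_{i,j}(1+x_ix_j')^{-\theta}$. The underlying algebraic symmetry is a form of the Cauchy identity for Jack polynomials \cite{Sta}, and proving uniqueness by duality is classical \cite[Section 4.4]{EK}. What matters here is that the kernel is \emph{bounded}, so no moment problem arises. Once uniqueness is known, each convergence theorem reduces to a second order expansion of one step.

For Theorem \ref{thm:gauss} we apply a discrete maximum principle to the elementary symmetric functions. For Theorem \ref{thm:airy} we verify the characterization of the Airy$_\beta$ line ensemble due to Huang--Zhang \cite{HZ}. The required local law is proved by the method of characteristics, as in the work of Huang--Landon \cite{HL} and Adhikari--Huang \cite{AH} on Dyson Brownian motion.

Section \ref{sec:prelim} sets up the martingale problem. Section \ref{sec:limit} solves it and proves Theorem \ref{thm:jacobi}. Theorems \ref{thm:iid} and \ref{thm:invariant} are proved in Section \ref{sec:matrix}. Sections \ref{sec:long} and \ref{sec:short} treat long and short times.

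\section{Preliminaries on the Martingale Problem}\label{sec:prelim}

Throughout, $b:=\theta^{-1}-1$, and the constants $c,C>0$ may depend on $\theta$.

\subsection{The State Space}
Let
\[ \Omega:=\Bigl\{\omega=(x,p_1):\ x_1\ge x_2\ge\cdots\ge0,\ \ \sum_ix_i\le p_1<\infty\Bigr\} \]
with the product topology. The sets $\{p_1\le R\}$ are compact. Define
\[ \delta:=p_1-\sum_ix_i,\qquad p_k:=\sum_ix_i^k\quad(k\ge2), \]
and let $\nu_\omega$ be the measure with mass $\delta$ at $0$ and mass $x_i$ at $x_i$ for each $i$. Then
\[ p_k=\int x^{k-1}\,\nu_\omega(dx)\le p_1^k,\qquad k\ge1. \]
The functions $p_k$ are continuous because $x_i\le p_1/i$. They separate points because $\nu_\omega$ has compact support. Through them, every symmetric function becomes a function on $\Omega$.

We view a finite nonnegative vector as a point of $\Omega$ with $\delta=0$. Such points are dense, as one sees by splitting $\delta$ into many equal parts. In particular, the vector $(1/N,\ldots,1/N)\in\R^N$ converges to the point
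\[ \omega_*:\qquad x=0,\quad p_1=1 . \]

\subsection{The Generator}
On smooth functions of finitely many $p_k$, define
\begin{equation}\label{eq:L}
L:=\sum_{k\ge1}\Bigl(\frac k2\sum_{a=1}^{k-1}p_ap_{k-a}+\frac b2k(k-1)p_k\Bigr)\frac{\partial}{\partial p_k}+\frac1{2\theta}\sum_{k,l\ge1}kl\,p_{k+l}\frac{\partial^2}{\partial p_k\partial p_l}.
\end{equation}
On symmetric polynomials in finitely many variables, $L$ equals $\frac1{2\theta}\sum_i x_i^2\partial_i^2+\sum_{i\ne j}\frac{x_ix_j}{x_i-x_j}\partial_i$. Up to a multiple of the Euler operator, this is the Laplace--Beltrami operator for Jack polynomials. By \cite[Theorem 3.1]{Sta},
\begin{equation}\label{eq:eigen}
LJ_\kappa=\Bigl(\sum_{\square\in\kappa}c(\square)\Bigr)J_\kappa .
\end{equation}

Let $\cD$ be the algebra of functions $\phi(p_1,\ldots,p_d)$, with $d$ arbitrary and $\phi$ smooth, which vanish for large $p_1$. Since $p_k\le p_1^k$, we may always take $\phi$ compactly supported. For $f\in\cD$, both $f$ and $Lf$ are bounded and continuous.

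\begin{definition}
A \emph{solution} is a continuous $\Omega$-valued process $(\omega_t)_{t\ge0}$ such that $f(\omega_t)-\int_0^tLf(\omega_s)\,ds$ is a martingale for every $f\in\cD$.
\end{definition}

\begin{lemma}\label{lem:ito}
Let $\omega_t$ be a solution with $p_1(\omega_0)$ bounded, and write $\nu=\nu_{\omega_t}$.
\begin{enumerate}
\item[(i)] The variable $\sup_{s\le t}p_1(\omega_s)$ has all moments. For every symmetric function $f$, the process $f(\omega_t)-\int_0^tLf(\omega_s)\,ds$ is a martingale.
\item[(ii)] For smooth $\varphi:[0,\infty)\to\C$ with $\varphi(0)=0$, the process $\int x^{-1}\varphi(x)\,\nu(dx)$ is a continuous semimartingale with drift
\[ \frac12\iint\frac{\varphi'(x)-\varphi'(\tilde x)}{x-\tilde x}\,\nu(dx)\nu(d\tilde x)+\frac b2\int x\varphi''(x)\,\nu(dx). \]
The bracket of two such processes has density $\theta^{-1}\int x\varphi'(x)\psi'(x)\,\nu(dx)$.
\end{enumerate}
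\end{lemma}

\begin{proof}
Stop the process when $p_1$ reaches $R$, and apply the definition to cutoffs of $p_k$ and $p_kp_l$. This shows that $p_k$ is a semimartingale with drift $Lp_k$, and that $d\langle p_k,p_l\rangle=\theta^{-1}klp_{k+l}\,dt$. In particular, $p_1$ is a local martingale with $d\langle p_1\rangle\le\theta^{-1}p_1^2\,dt$. The Burkholder--Davis--Gundy (BDG) and Gronwall inequalities give the moment bound, and (i) follows.

For $\varphi=x^k$, the formulas in (ii) are those just obtained. Up to the stopping time, they are continuous in $\varphi\in C^2[0,R]$. Polynomial approximation proves (ii).
\end{proof}

\section{The Limit Process}\label{sec:limit}

In this section we prove the following theorem, and deduce Theorem \ref{thm:jacobi}.

\begin{theorem}\label{thm:wellposed}
For each point of $\Omega$ there is a solution started from that point. It is unique in law and Markov.
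\end{theorem}

\subsection{A Convergence Criterion}

\begin{proposition}\label{prop:criterion}
For each $N$, let $(\omega^{(T)})_{T\ge0}$ be an $\Omega$-valued sequence adapted to a filtration $(\cF_T)$, and let $h_T\geq0$ be deterministic. Put
\[ \mathrm{err}_T(f):=\E[f(\omega^{(T)})\mid\cF_{T-1}]-f(\omega^{(T-1)})-h_TLf(\omega^{(T-1)}). \]
Assume that $\omega^{(0)}$ is deterministic and converges to $\omega_0$, and that $p_1(\omega^{(T)})$ is a martingale. Assume also that for all $t,R>0$ and $f\in\cD$,
\begin{equation}\label{eq:criterion}
\max_{T\le T(t)+1}h_T\to0,\qquad\sum_{T\le T(t)}\E\bigl[|\mathrm{err}_T(f)|;\ p_1(\omega^{(T-1)})\le R\bigr]\to0 .
\end{equation}
Then the processes $\omega^{(T(t))}$ are tight in the Skorokhod space, and every limit point is a solution started from $\omega_0$.
\end{proposition}

\begin{proof}
Let $\varsigma$ be the first $T$ with $p_1(\omega^{(T)})>R$. Doob's inequality gives $\P(\varsigma<\infty)\le C/R$, which is compact containment. For $f\in\cD$, the process
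\begin{equation}\label{eq:approxmart}
f(\omega^{(T\wedge\varsigma)})-\sum_{\tau\le T\wedge\varsigma}h_\tau Lf(\omega^{(\tau-1)}),\qquad T\le T(t),
\end{equation}
is a martingale plus a process whose total variation tends to $0$ in $L^1$.

Let $f_1,f_2$ be the values of $f$ along the stopped chain at two bounded stopping times, the second following the first within clock time $\eta$. Write $(f_2-f_1)^2=(f_2^2-f_1^2)-2f_1(f_2-f_1)$ and apply \eqref{eq:approxmart} to $f$ and $f^2$. This gives $\E(f_2-f_1)^2\le C_f\eta+o(1)$. Since $R$ is arbitrary, Aldous' criterion shows that $f(\omega^{(T(t))})$ is tight. The algebra $\cD$ is dense in the continuous functions for uniform convergence on compact sets, so $\omega^{(T(t))}$ is tight by \cite[Theorem 3.9.1]{EK}.

Since $L$ has order two, $L(f-a)^4$ vanishes wherever $f=a$. Expanding the fourth power, we get
\[ \E\bigl[(f(\omega^{(T)})-f(\omega^{(T-1)}))^4\mid\cF_{T-1}\bigr]\le C_f\sum_{r=1}^4|\mathrm{err}_T(f^r)| . \]
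Hence the largest jump of $f$ before time $t$ tends to $0$ in probability, and limit points are continuous.

Finally, test an increment of \eqref{eq:approxmart} against a bounded continuous function of the past. Removing the stopping changes the expectation by $O(1/R)$, because $f$ and $Lf$ are bounded. Letting $N\to\infty$ and then $R\to\infty$ gives the martingale property of the limit.
\end{proof}

\begin{lemma}\label{lem:jacobistep}
Consider the chain \eqref{eq:kernel} with arbitrary parameters and an arbitrary deterministic starting vector. Let $\omega^{(T)}$ be a fixed positive multiple of $\by^{(T)}\prod_{\tau\le T}B_\tau/A_\tau$. Then $p_1(\omega^{(T)})$ is a martingale, and \eqref{eq:criterion} holds with $h_T=1/A_T-1/B_T$.
\end{lemma}

\begin{proof}
We have $h_T\le1/(N-1)$. By homogeneity, one step multiplies the conditional expectation of $J_\kappa$ by
\begin{equation}\label{eq:multiplier}
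\prod_{\square\in\kappa}\Bigl(1+\frac{c(\square)h_T}{1+c(\square)/B_T}\Bigr)=1+h_T\sum_{\square\in\kappa}c(\square)+O_\kappa(h_T/N).
\end{equation}
For $\kappa=(1)$ this equals $1$, so $p_1$ is a martingale.

The Jack functions form a basis. Hence \eqref{eq:eigen} gives $\mathrm{err}_T(f)=O_{f,R}(h_T/N)$ on $\{p_1(\omega^{(T-1)})\le R\}$ for every symmetric function $f$. On this event, the increments $\Delta p_k$ therefore have conditional moments
\[ \E\,\Delta p_k=h_TLp_k+O(h_T/N),\quad \E\,\Delta p_k\Delta p_l=h_T\theta^{-1}klp_{k+l}+O(h_T/N),\quad\E(\Delta p_k)^4=O(h_T/N). \]
By Cauchy--Schwarz, $\E|\Delta p_k|^3=O(h_TN^{-1/2})$. Taylor's formula now gives $\mathrm{err}_T(f)=O(h_TN^{-1/2})$ for $f\in\cD$, and $\sum_{T\le T(t)}h_T\le t$.
\end{proof}

\subsection{Self-Duality}
For $\omega,\omega'\in\Omega$, define
\[ F(\omega,\omega'):=\exp\Bigl(-\theta\iint\frac{\log(1+xy)}{xy}\,\nu_\omega(dx)\,\nu_{\omega'}(dy)\Bigr). \]
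This function is symmetric and continuous, and takes values in $(0,1]$.

\begin{proposition}\label{prop:duality}
If $\omega_t$ and $\omega_t'$ are independent solutions with $p_1(\omega_0)$ and $p_1(\omega_0')$ bounded, then
\[ \E F(\omega_t,\omega_0')=\E F(\omega_0,\omega_t'). \]
\end{proposition}

\begin{proof}
Fix $\omega'$, write $\nu'=\nu_{\omega'}$, and apply Lemma \ref{lem:ito}(ii) to $\varphi(x)=\int y^{-1}\log(1+xy)\,\nu'(dy)$. We have
\[ \varphi'(x)=\int\frac{\nu'(dy)}{1+xy},\qquad\frac{\varphi'(x)-\varphi'(\tilde x)}{x-\tilde x}=-\int\frac{y\,\nu'(dy)}{(1+xy)(1+\tilde xy)} . \]
By It\^o's formula, the drift of $F(\omega_t,\omega')$ is $G(\omega_t,\omega')$, where
\[ G=\frac{\theta F}2\biggl[\int y\Bigl(\int\frac{\nu(dx)}{1+xy}\Bigr)^2\nu'(dy)+b\iint\frac{xy\,\nu(dx)\nu'(dy)}{(1+xy)^2}+\int x\Bigl(\int\frac{\nu'(dy)}{1+xy}\Bigr)^2\nu(dx)\biggr]. \]
The first term comes from the interaction and the third from the bracket. Exchanging $\omega$ and $\omega'$ exchanges these two terms, so $G$ is symmetric.

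The function $G$ is continuous, and $|G|\le Cp_1(\omega)^2p_1(\omega')^2$. By Lemma \ref{lem:ito}(i), the local martingale part of $F(\omega_t,\omega')$ is a martingale. Therefore both partial derivatives of $(s,t)\mapsto\E F(\omega_s,\omega'_t)$ equal the continuous function $\E G(\omega_s,\omega_t')$. So $\E F(\omega_s,\omega'_t)$ depends only on $s+t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:wellposed}]
Existence follows from Proposition \ref{prop:criterion}, Lemma \ref{lem:jacobistep} with $\alpha_T=1$ and $M_T=N$, and the density of finite vectors.

The family of functions $F(\cdot,\omega')$ is closed under multiplication, since a sum of two measures of the form $\nu_{\omega'}$ is again of this form. It separates points, since for a single particle $a>0$,
\[ F(\omega,a)^{-1/\theta}=e^{\delta a}\prod_i(1+ax_i). \]
Hence this family determines probability measures on $\Omega$ \cite[Theorem 3.4.5]{EK}.

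Fix one solution from each $\omega'$. Proposition \ref{prop:duality} shows that, for any solution $\omega_t$, the law of $\omega_t$ is determined by the law of $\omega_0$. If $p_1(\omega_0)$ is unbounded, we first condition on $p_1(\omega_0)\le R$ and then let $R\to\infty$. Uniqueness of one-dimensional distributions for all initial laws implies uniqueness in law and the Markov property \cite[Theorem 4.4.2 and Corollary 4.4.3]{EK}.
\end{proof}

\subsection{The Line Ensemble}
From now on, $\omega_t$ is the solution started from $\omega_*$. We write $x_i(t)$, $\delta(t)$, $p_k(t)$ for the values of these functions at $\omega_t$, and define
\[ \fx_i(t):=\log x_i(t). \]

The elementary symmetric functions on $\Omega$ are given by $\sum_ke_ka^k=e^{\delta a}\prod_i(1+ax_i)$. They are the Jack functions of single columns, so $Le_k=-\binom k2e_k$ by \eqref{eq:eigen}. When $e_k>0$, put $\pi_i^k:=x_i\partial_ie_k/e_k$, with the derivative taken at fixed $\delta$. The function $e_k$ is homogeneous of degree $k$ in $(\delta,x)$, has nonnegative coefficients, and is affine in each $x_i$. Thus $0\le\pi_i^k\le1$ and $\sum_i\pi_i^k\le k$. By the chain rule,
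\begin{equation}\label{eq:ebracket}
d\langle e_k,e_l\rangle=\theta^{-1}e_ke_l\sum_i\pi_i^k\pi_i^l\,dt .
\end{equation}

\begin{lemma}\label{lem:nodust}
Almost surely, for all $t>0$ we have $\delta(t)=0$ and $x_i(t)>0$ for every $i$.
\end{lemma}

\begin{proof}
The process $Z_k(t)=e^{\binom k2t}e_k(t)$ is a nonnegative martingale with $Z_k(0)=1/k!$. By the maximal inequality and the Borel--Cantelli lemma, $\sup_tZ_k(t)\le k^2/k!$ for all large $k$. Since $\delta^k/k!\le e_k$, this gives
\[ \delta(t)\le k^{2/k}e^{-(k-1)t/2}\qquad\text{for all }t. \]
Letting $k\to\infty$ shows that $\delta(t)=0$ for $t>0$.

By \eqref{eq:ebracket}, $d\langle Z_k\rangle\le\theta^{-1}kZ_k^2\,dt$. So $Z_k$ is the stochastic exponential of a martingale with bracket at most $kt/\theta$, and it never vanishes. When $\delta=0$, positivity of $e_k$ means that $x_k>0$.
\end{proof}

Combining Theorem \ref{thm:wellposed} and Lemma \ref{lem:nodust}, we obtain the statement used in all of our convergence proofs.

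\begin{proposition}\label{prop:invariance}
If the hypotheses of Proposition \ref{prop:criterion} hold with $\omega_0=\omega_*$, then $\omega^{(T(t))}$ converges in distribution to the process $\omega_t$, and $\log x_i(\omega^{(T(t))})\to\fx_i(t)$ as a line ensemble.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:jacobi}]
The convergence follows from Lemma \ref{lem:jacobistep} and Proposition \ref{prop:invariance}. Expanding $p_1^d$ in Jack functions and using \eqref{eq:multiplier}, we see that $\E p_1(\omega^{(T)})^d$ stays bounded when $\gamma_T$ does. So the products in \eqref{eq:moments} are uniformly integrable. Lemma \ref{lem:nodust} gives $p_k(t)=\sum_ie^{k\fx_i(t)}$, also for $k=1$, and \eqref{eq:moments} follows.
\end{proof}

\section{Products of Matrices}\label{sec:matrix}

We now prove Theorems \ref{thm:invariant} and \ref{thm:iid}. Let $\hat X_T=s_T^{-1/2}X_T$ in the first case and $\hat X_T=N^{-1/2}X_T$ in the second. Define
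\[ S_0:=I/N,\qquad S_T:=\hat X_TS_{T-1}\hat X_T^*,\qquad H_T:=\hat X_T^*\hat X_T-I, \]
and let $\omega^{(T)}$ be the spectrum of $S_T$. It is also the spectrum of $S_{T-1}+S_{T-1}^{1/2}H_TS_{T-1}^{1/2}$. In both cases $H_T$ is conditionally centered, so $\tr S_T$ is a martingale. By Proposition \ref{prop:invariance}, convergence follows once \eqref{eq:criterion} is checked.

For quaternions, $\tr$ denotes the real part of the trace. For self-adjoint $V$, put
\[ \|V\|_*^2:=(\tr V)^2+\tr V^2 . \]

\begin{lemma}\label{lem:taylor}
Let $S\ge0$ be deterministic with $\tr S\le R$, and write $p_k=\tr S^k$. Let $H\ge-I$ be random, centered and square integrable, and put $V=S^{1/2}HS^{1/2}$. For $h\ge0$, set
\[ r_{kl}:=\E\bigl[\tr(S^kH)\tr(S^lH)\bigr]-h\theta^{-1}p_{k+l},\qquad r'_{kl}:=\E\tr(S^kHS^lH)-h(p_kp_l+bp_{k+l}). \]
If $f=\phi(p_1,\ldots,p_d)\in\cD$, then, with a constant independent of $N$,
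\[ |\E f(S+V)-f(S)-hLf(S)|\le C_{f,R}\Bigl(\E\min(\|V\|_*^2,\|V\|_*^3)+\sum_{k,l=1}^d(|r_{kl}|+|r_{kl}'|)\Bigr). \]
\end{lemma}

\begin{proof}
For $\|V\|_*\le1$,
\[ \tr(S+V)^k=p_k+k\tr(S^kH)+\frac k2\sum_{a=1}^{k-1}\tr(S^aHS^{k-a}H)+O(\|V\|_*^3). \]
The linear and quadratic terms are $O(\|V\|_*)$ and $O(\|V\|_*^2)$ for every $V$. Since $f$ is bounded, its second order expansion in $V$ has remainder $O(\min(\|V\|_*^2,\|V\|_*^3))$. Take expectations and compare with \eqref{eq:L}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:invariant}}
Condition on the singular values of all the factors. By passing to subsequences, we may treat them as deterministic and as satisfying the hypothesis. Then the $H_T$ are independent, and each has the form $H=UDU^*$, with $U$ Haar distributed and $D$ real, diagonal and traceless. Since $h_T\le\|H_T\|^2/N$, the first condition in \eqref{eq:criterion} holds.

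The traceless self-adjoint matrices form an irreducible real representation of $\U_\beta(N)$, of dimension $(N-1)(1+\theta N)$. On this space the covariance of $H$ is therefore $v$ times the identity, where
\[ v=\frac{\tr H^2}{(N-1)(1+\theta N)}=\theta^{-1}h\,(1+O(1/N)). \]
Let $E$ run over an orthonormal basis of all self-adjoint matrices. For self-adjoint $B$ we have $\sum_EEBE=\theta(\tr B)I+(1-\theta)B$, as one checks for diagonal $B$ in the standard basis. Thus
\begin{align*}
\E\bigl[\tr(S^kH)\tr(S^lH)\bigr]&=v\,(p_{k+l}-p_kp_l/N),\\
\E\tr(S^kHS^lH)&=v\,(\theta p_kp_l+(1-\theta-1/N)p_{k+l}).
\end{align*}
It follows that $r_{kl}$ and $r'_{kl}$ are $O(h/N)$, and that $\E\|V\|_*^2=O(\|H\|^2/N)$.

As a function of $U$, the norm $\|V\|_*$ is $CR\|H\|$-Lipschitz for the Hilbert--Schmidt distance. For $\beta=1$ we may take $U$ in the special orthogonal group. A $1$-Lipschitz function on these groups is subgaussian about its mean with variance $O(1/N)$ \cite[Theorem 5.17]{Mec}. Hence $\E\|V\|_*^3=O(N^{-3/2}\|H\|^3)$. By Lemma \ref{lem:taylor},
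\[ |\mathrm{err}_T(f)|\le C_{f,R}\bigl(h_T/N+N^{-3/2}\|H_T\|^3\bigr)\qquad\text{on }\{\tr S_{T-1}\le R\}, \]
which proves \eqref{eq:criterion}. \qed

\subsection{Proof of Theorem \ref{thm:iid}: Sufficiency}
Here $h_T=1/N$. If $|\E\xi^2|=1$, then $\xi$ is a unimodular constant times a real variable, and we may assume it is real. Fix $t$. All estimates below are uniform in $T\le tN$.

\smallskip
\textbf{Step 1: truncation.} Let $\eta_N=N^{-1}+\sup_{x\ge N}x^3\P(|\xi|>x)$, which tends to $0$. Let $\mathcal G$ be the union of $\{|\xi|>N\}$ and an independent event of probability $\eta_NN^{-3}$. Define $\tilde\xi=\xi$ off $\mathcal G$, and $\tilde\xi=\E[\xi\mid\mathcal G]$ on $\mathcal G$. Integrating the tail gives
\[ \E[|\xi|;|\xi|>N]\le\tfrac32\eta_NN^{-2},\qquad\E[|\xi|^2;|\xi|>N]\le3\eta_NN^{-1},\qquad\E[|\xi|^4;|\xi|\le N]=o(N). \]
Since $\E\xi=0$, the first bound gives $|\E[\xi\mid\mathcal G]|\le3N/2$. Therefore
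\[ \E\tilde\xi=0,\qquad\E|\tilde\xi|^2=1-o(1/N),\qquad\E|\tilde\xi|^4=o(N),\qquad\P(\tilde\xi\ne\xi)=o(N^{-3}). \]
With probability tending to $1$, this replacement leaves the first $tN$ factors unchanged. Normalizing $\tilde\xi$ to have variance $1$ multiplies $S_T$ by $1+o(1)$.

So we may assume that the entries are copies of a centered variable $\xi_N$ of variance $1$, with $\xi_N\to\xi$ in $L^2$ and $\mu_4:=\E|\xi_N|^4=o(N)$. Put $\chi:=|\E\xi_N^2|^2$. Then $\chi=1$ if $\beta=1$, and $\limsup\chi<1$ if $\beta=2$.

\smallskip
\textbf{Step 2: second moments.} Expanding in the entries gives
\begin{align}
N\,\E\bigl[\tr(AH)\tr(BH)\bigr]&=\tr AB+\chi\tr AB^\top+(\mu_4-2-\chi)\sum_iA_{ii}B_{ii},\label{eq:cov1}\\
N\,\E\tr(AHBH)&=\tr A\tr B+\chi\tr AB^\top+(\mu_4-2-\chi)\sum_iA_{ii}B_{ii}.\label{eq:cov2}
\end{align}
Set $P_T=\E(\tr S_T)^2$, $Q_T=\E\sum_i(S_T)_{ii}^2$ and $W_T=\E\tr S_TS_T^\top$. We have $(S_{T+1})_{ij}=N^{-1}\zeta_iS_T\zeta_j^*$, where the $\zeta_i$ are the rows of $X_{T+1}$. The variance of $\zeta_iA\zeta_i^*$ is the right side of \eqref{eq:cov1} with $B=A$. Hence
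\[ 0\le P_{T+1}-P_T\le\frac{2P_T+\mu_4Q_T}N,\qquad Q_{T+1}\le\frac{3P_T+\mu_4Q_T}N,\qquad W_{T+1}\le Q_{T+1}+\chi W_T . \]
Initially $P_0=1$ and $Q_0=W_0=1/N$. Once $\mu_4\le N/2$, induction gives $Q_T\le6P_T/N$ and $P_T\le e^{5T/N}$. Consequently
\begin{equation}\label{eq:deloc}
\mu_4Q_T=o(1),\qquad\text{and}\qquad W_T=O(1/N)\ \text{ if }\beta=2 .
\end{equation}

Take $S=S_{T-1}$, $A=S^k$ and $B=S^l$. On $\{\tr S\le R\}$ we have $0\le S^k\le R^{k-1}S$. So the diagonal sums in \eqref{eq:cov1} and \eqref{eq:cov2} are at most $C\sum_iS_{ii}^2$. Likewise $0\le\tr AB^\top\le C\tr SS^\top$, and $\tr AB^\top=p_{k+l}$ when $\beta=1$. Write $\E'$ for the expectation restricted to $\{\tr S\le R\}$. By \eqref{eq:deloc},
\[ \E'(|r_{kl}|+|r_{kl}'|)=o(1/N). \]

\smallskip
\textbf{Step 3: the remainder.} Fix $K$, and write $\xi_N=\xi'+\xi''$, where $\xi'$ is $\xi_N\mathbf 1_{|\xi_N|\le K}$ minus its mean. Then $\E|\xi''|^4\le16\mu_4$, and $\rho_K:=\limsup_N\E|\xi''|^2$ tends to $0$ as $K\to\infty$.

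Split $v_i:=S^{1/2}\zeta_i^*$ accordingly as $v_i'+v_i''$, where now the $\zeta_i$ are the rows of $X_T$. Given $S$, the matrix $V$ is the centered average of the i.i.d.\ matrices $v_iv_i^*$. Let $V'$ be the centered average of the $v_i'v_i'^*$, and let $V''=V-V'$.

The Marcinkiewicz--Zygmund inequality in a Hilbert space gives first $\E'|v_i'|^8\le C_{K,R}$, and then $\E'\|V'\|_*^4\le C_{K,R}N^{-2}$. The variance formula for quadratic forms gives
\[ \E'|v_i|^4\le3R^2+\mu_4Q_{T-1},\qquad\E'|v_i''|^4\le3R^2(\E|\xi''|^2)^2+16\mu_4Q_{T-1}. \]
Therefore, by Cauchy--Schwarz and \eqref{eq:deloc},
\[ N\,\E'\|V''\|_*^2\le C\,\E'\bigl(|v_1|^2|v_1''|^2+|v_1''|^4\bigr)\le C_R\,\rho_K+o(1). \]
Now $\min(\|V\|_*^2,\|V\|_*^3)\le8\|V'\|_*^3+4\|V''\|_*^2$. Letting $N\to\infty$ and then $K\to\infty$ shows that $\E'\min(\|V\|_*^2,\|V\|_*^3)=o(1/N)$. Together with Step 2 and Lemma \ref{lem:taylor}, this proves \eqref{eq:criterion}. \qed

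\subsection{Proof of Theorem \ref{thm:iid}: Necessity}
Symmetrization, Khintchine's inequality and Jensen's inequality give $\E|\sum_j\xi_ju_j|\ge c\,\E|\xi|$ for every unit vector $u$, where the $\xi_j$ are independent copies of $\xi$. By the Paley--Zygmund inequality, there is $c_0>0$ such that $\P(|\sum_j\xi_ju_j|\ge c_0)\ge c_0$ for all such $u$. Put $q_N=\P(|\xi|>3N/c_0)$, and note that $q_N=O(N^{-2})$.

Condition on $\cF_T$. Let $u$ be a top unit eigenvector of $S_T$, and let $v=\hat X_{T+1}u$. Then
\[ \|S_{T+2}\|\ge\|S_T\|\,|\hat X_{T+2}v|^2 . \]
For large $N$, with probability at least $1/2$ we have $|v|\le2$, and $|v_j|\ge c_0N^{-1/2}$ for at least $c_0N/2$ indices $j$. Fix such a vector $v$, one of these indices $j$, and a row $(\xi_1,\ldots,\xi_N)$ of $X_{T+2}$. Consider the event that $\xi_j$ is the only entry of the row with modulus above $3N/c_0$, and that $|\sum_{l\ne j}\xi_lv_l|\le\sqrt N$. Its probability is at least $q_N(1-Nq_N-4/N)\ge q_N/2$, and it forces $|\hat X_{T+2}v|\ge2$.

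These events are disjoint for different $j$ and independent for different rows. Hence
\[ \P\bigl(\|S_{T+2}\|\ge4\|S_T\|\ \big|\ \cF_T\bigr)\ge cN^2q_N . \]
So the probability that $\|S_{T+2}\|<4\|S_T\|$ for all $N\le T\le2N$ is at most $\exp(-cN^3q_N/2)$. If $\log\|S_{\lfloor Nt\rfloor}\|$ converges uniformly on $[1,3]$ to a continuous process, this probability tends to $1$. Thus $N^3q_N\to0$, and \eqref{eq:tail} follows by monotonicity of the tail. \qed

\section{Long Time Asymptotics}\label{sec:long}

In this section we prove Theorem \ref{thm:gauss}. By \eqref{eq:ebracket} and It\^o's formula,
\begin{equation}\label{eq:loge}
\log e_k(t)=-\log k!-\Bigl(\binom k2+\frac k{2\theta}\Bigr)t+\cM_k(t)+U_k(t),
\end{equation}
where the $\cM_k$ are martingales and
\[ d\langle\cM_k,\cM_l\rangle=\theta^{-1}\sum_i\pi_i^k\pi_i^l\,dt,\qquad U_k(t)=\frac1{2\theta}\int_0^t\Bigl(k-\sum_i(\pi_i^k)^2\Bigr)ds . \]
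The brackets grow at most linearly, so $\cM_k(t)=o(t)$ almost surely. The functions $U_k$ are $C^1$, with $U_0=0$ and $0\le U_k'\le k/2\theta$.

\begin{lemma}\label{lem:U}
Almost surely, for each $k$, the derivative $U_k'(t)$ decays exponentially as $t\to\infty$.
\end{lemma}

\begin{proof}
For $t>0$ we have $\delta=0$, so $\sum_i\pi_i^k=k$. Let $x^i$ denote the sequence $x$ with $x_i$ removed. Then
\begin{equation}\label{eq:Uprime}
2\theta U_k'=\sum_i\pi_i^k(1-\pi_i^k)=\sum_i\frac{x_ie_{k-1}(x^i)e_k(x^i)}{e_k^2}\le(k+1)\frac{e_{k-1}e_{k+1}}{e_k^2}.
\end{equation}
Inserting \eqref{eq:loge}, we get
\begin{equation}\label{eq:Uineq}
U_k'\le\exp\bigl(-t+U_{k-1}+U_{k+1}-2U_k+o(t)\bigr),\qquad k\geq1.
\end{equation}

Fix $0<\eta<1/4$ and an integer $K\ge1/(2\theta\eta)$, and consider
\[ \Gamma(t):=\max_{0\le k\le K}\bigl(U_k(t)-\eta k^2t\bigr). \]
We claim that for large $t$, every maximizing index $k$ satisfies $U_k'\le\eta k^2$. This is clear for $k=0$. For $k=K$ it follows from $U_K'\le K/2\theta$. For $0<k<K$, maximality gives $U_{k-1}+U_{k+1}-2U_k\le2\eta t$, and then $U_k'\le e^{-t/4}$ by \eqref{eq:Uineq}.

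So $\Gamma$ is eventually nonincreasing, and $\limsup_t U_k(t)/t\le\eta k^2$ for $k\le K$. Since $\eta$ is arbitrary, $U_k(t)=o(t)$ for all $k$. Now \eqref{eq:Uineq} gives $U_k'\le e^{-t+o(t)}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gauss}]
The numbers $\pi_i^k\in[0,1]$ are nonincreasing in $i$ and sum to $k$. By \eqref{eq:Uprime} and Lemma \ref{lem:U}, $\sum_i\pi_i^k(1-\pi_i^k)\to0$. Rounding each $\pi_i^k$ to the nearest integer, we see that $\pi^k$ converges in $\ell^1$ to the indicator of $\{1,\ldots,k\}$. Hence, almost surely,
\[ \frac{\langle\cM_k,\cM_l\rangle_t}t\to\frac{\min(k,l)}\theta,\qquad1\ge\frac{x_1\cdots x_k}{e_k}\ge1-\sum_{i\le k}(1-\pi_i^k)\to1 . \]
Each $U_k$ is almost surely bounded, so \eqref{eq:loge} gives
\[ \fx_k(t)=-(k-1+1/\beta)t+\cM_k(t)-\cM_{k-1}(t)+O(1) \]
almost surely as $t\to\infty$. The brackets of the martingales $\cM_k-\cM_{k-1}$, divided by $t$, converge to $2/\beta$ times the identity matrix. The martingale central limit theorem \cite[Theorem 7.1.4]{EK} completes the proof.
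\end{proof}

\section{Short Time Asymptotics}\label{sec:short}

In this section we prove Theorem \ref{thm:airy}. We begin with the characterization that we will verify.

Let $\HH$ be the upper half plane. A \emph{Nevanlinna function} is a holomorphic map $\Psi:\HH\to\HH\cup\R$, extended to the lower half plane by reflection. It has a representation
\begin{equation}\label{eq:nev}
\Psi(w)=c_1+c_2w+\int\Bigl(\frac1{x-w}-\frac x{1+x^2}\Bigr)\varrho(dx),\qquad c_1\in\R,\quad c_2\ge0.
\end{equation}
It is \emph{particle-generated} if $\varrho$ is a locally finite sum of unit masses. We call it \emph{$C$-Airy-like} if, in addition, its poles are at most $C$ and
\begin{equation}\label{eq:airylike}
|\Psi(w)-\sqrt w|\le C\,\frac{(\Im\sqrt w)^{1/2}}{\Im w}\qquad\text{whenever }\ \Im w\ge C\sqrt{1+\max(\Re w,0)} .
\end{equation}

\begin{theorem}[{Huang--Zhang \cite[Section 1.3]{HZ}}]\label{thm:HZ}
Let $(\Psi_u)_{u\in\R}$ be random particle-generated Nevanlinna functions, continuous in $u$ for locally uniform convergence. Assume the following.
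\begin{enumerate}
\item[(i)] There are $u_j\to-\infty$ and a tight family of random variables $C_j$ such that $\Psi_{u_j}$ is $C_j$-Airy-like.
\item[(ii)] For nonreal $w$,
\[ d\Psi_u(w)=d\cM_u(w)+\Bigl(\frac{2-\beta}{2\beta}\,\partial_w^2\Psi_u+\Psi_u\partial_w\Psi_u-\frac12\Bigr)du, \]
where the $\cM_u(w)$ are continuous martingales with
\[ d\langle\cM(w),\cM(w')\rangle=\frac2\beta\,\partial_w\partial_{w'}\frac{\Psi_u(w)-\Psi_u(w')}{w-w'}\,du , \]
interpreted by continuity when $w=w'$.
\end{enumerate}
Then the poles of $\Psi_u$ form the Airy$_\beta$ line ensemble.
\end{theorem}

We will use two standard facts. First, locally uniform convergence of Nevanlinna functions implies vague convergence of their measures. Second,
\begin{equation}\label{eq:harnack}
|\Psi'(w)|\le\Im\Psi(w)/\Im w\le|\Psi(w)|/\Im w .
\end{equation}
In particular, a bound on $\Psi$ at one point bounds $\Psi$ and its derivatives on compact subsets of $\HH$.

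\subsection{The Top Particle}

\begin{lemma}\label{lem:top}
There are $c,C>0$ such that $\P(\fx_1(t)\ge1+\log t+h)\le Ce^{-cht^{-2/3}}$ for all $0<t\le c$ and $h\ge0$.
\end{lemma}

\begin{proof}
Fix $K$. For a partition $\lambda=(k_1,\ldots,k_n)$ of $K$, let $u_\lambda(s)=\E\prod_ip_{k_i}(s)$. By Lemma \ref{lem:ito}(i) and \eqref{eq:L}, these functions solve a finite linear system $u'=\mathsf Lu$, and the off-diagonal entries of $\mathsf L$ are nonnegative. We construct a supersolution.

Let $a_k(s)=(ks)^{k-1}/k!$. Then $a_k(0)=p_k(\omega_*)$. Abel's identity and Stirling's formula give
\[ a_k'=\frac k2\sum_{j=1}^{k-1}a_ja_{k-j},\qquad a_k(s)\asymp s^{-1}k^{-3/2}(es)^k . \]
Let $A\ge1$, suppose $AtK^{3/2}\le1$, and put $\rho_k(s)=a_k(s)e^{Ask^{3/2}}$ for $s\le t$ and $k\le K$. Then
\[ \frac{\rho_k'}{\rho_k}-\frac k2\sum_{j=1}^{k-1}\frac{\rho_j\rho_{k-j}}{\rho_k}=Ak^{3/2}+\frac k2\sum_{j=1}^{k-1}\frac{a_ja_{k-j}}{a_k}\Bigl(1-e^{-As(k^{3/2}-j^{3/2}-(k-j)^{3/2})}\Bigr)\ge cAk^2 . \]
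Indeed, every summand is nonnegative, and each summand with $k/3\le j\le2k/3$ is at least $c\,s^{-1}k^{-3/2}\cdot Ask^{3/2}$.

Also $\rho_{k+l}/(\rho_k\rho_l)\le Cs\min(k,l)^{3/2}$ when $k+l\le K$. Therefore
\[ \sum_{i<j}k_ik_j\frac{\rho_{k_i+k_j}}{\rho_{k_i}\rho_{k_j}}\le CsK\sum_ik_i^{5/2}\le C\sum_ik_i^2 . \]
These constants do not depend on $A$. For $\bar u_\lambda=\prod_i\rho_{k_i}$, we obtain
\[ \bar u_\lambda'-(\mathsf L\bar u)_\lambda\ge\bigl(cA-|b|/2-C/\theta\bigr)\,\bar u_\lambda\sum_ik_i^2\ge0 \]
if $A=A(\theta)$ is large. Since $\bar u(0)=u(0)$ and $e^{s\mathsf L}$ has nonnegative entries, $u(t)\le\bar u(t)$.

Now take $K=\lfloor(At)^{-2/3}\rfloor$. Then $\E x_1(t)^K\le\rho_K(t)\le C(et)^K$, and Markov's inequality proves the lemma.
\end{proof}

\subsection{A Local Law}
Let $g_s(z)=\int(x-z)^{-1}\nu_{\omega_s}(dx)$ and $D=z\partial_z$. Lemma \ref{lem:ito}(ii) with $\varphi=x/(x-z)$ gives
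\begin{equation}\label{eq:burgers}
dg=\Bigl(gDg+\frac b2(D^2+D)g\Bigr)ds+d\cM,\qquad d\langle\cM(z),\cM(z')\rangle=\frac1\theta\int\frac{xzz'\,\nu(dx)}{(x-z)^2(x-z')^2}\,ds ,
\end{equation}
with $g_0(z)=-1/z$.

Let $\cW:=\{w:\Re w\le0,\ \Im w\ge1\}$. For $w\in\cW$, small $t$ and $\e=2^{-1/3}t^{2/3}$, define
\[ y:=\sqrt{2\e w},\qquad m:=-\frac{1-y}t,\qquad z_s:=-m^{-1}e^{-ms},\qquad\eta_s:=\arg z_s\qquad(0\le s\le t). \]
The curve $z_s$ is a characteristic of the equation $\partial_sg=gDg$, and $g_0(z_0)=m$. With $\sigma=1-s/t$, we have
\begin{equation}\label{eq:char}
\log\frac{z_s}{es}=\bigl(-\log(1-\sigma)-\sigma\bigr)+\bigl(-\log(1-y)-y\bigr)+\sigma y .
\end{equation}

\begin{proposition}\label{prop:locallaw}
For each $p\ge2$ there is $C_p$ such that, for all $w\in\cW$,
\[ \limsup_{t\to0}\ \P\Bigl(\sup_{s\le t}\eta_s|g_s(z_s)-m|\ge|w|^{1/4}\Bigr)\le C_p|w|^{-p}. \]
\end{proposition}

\begin{proof}
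We take $t$ small in terms of $w$; the constants do not depend on $w$. Put $\mu=\Im m=\Im y/t$ and $\ell=|w|^{1/4}$. By \eqref{eq:char} and $t=\sqrt2\,\e^{3/2}$,
\[ \eta_s=\eta_t+\mu(t-s)=\eta_t+\sigma\Im y,\qquad\eta_t\sim\e\Im w,\qquad\mu\eta_t\to\Im\sqrt w\,\Im w\ge\sqrt{|w|/2}. \]
Thus $0<\eta_s<1$ and $\ell\le2\mu\eta_t$.

\smallskip
\textbf{Step 1: Gronwall's inequality.} Let $\Delta_s=g_s(z_s)-m$. Let $\varsigma$ be the first time at which $\eta_s|\Delta_s|=\ell$, or $t$ if there is none. By \eqref{eq:burgers},
\[ \Delta_s=\int_0^s\Delta_r\,Dg_r(z_r)\,dr+\Phi_s,\qquad\Phi_s:=\frac b2\int_0^s(D^2+D)g_r(z_r)\,dr+\int_0^sd\cM_r(z_r). \]
For $s\le\varsigma$,
\begin{equation}\label{eq:I}
|Dg_s(z_s)|\le I_s:=\int\frac{|z_s|\,\nu(dx)}{|x-z_s|^2}=\frac{\Im g_s(z_s)}{\sin\eta_s}\le\frac{\mu+\ell/\eta_s}{\sin\eta_s}\le\frac{C\mu}{\eta_s}.
\end{equation}
Integrating the penultimate bound gives
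\[ \int_r^sI\le\log\frac{\eta_r}{\eta_s}+C+\frac{C\ell}{\mu\eta_t}\le\log\frac{\eta_r}{\eta_s}+C. \]
Put $\Phi_r^*=\sup_{s\le r\wedge\varsigma}|\Phi_s|$. For $s\le\varsigma$, Gronwall's inequality yields
\begin{equation}\label{eq:gronwall}
\eta_s|\Delta_s|\le\eta_s\Phi_s^*+C\int_0^s\mu\Phi_r^*\,dr\le\Xi:=\eta_t\Phi_t^*+C\int_0^t\mu\Phi_r^*\,dr .
\end{equation}
The second inequality uses $\eta_s=\eta_t+\mu(t-s)$ and the monotonicity of $\Phi^*$.

\smallskip
\textbf{Step 2: the forcing term.} Define
\[ q_s:=\sup_{0\le x\le x_1(s)}\frac{\max(x,|z_s|)}{|x-z_s|}\le\frac1{\sin\eta_s}. \]
Since $(D^2+D)g=\int2xz(x-z)^{-3}\nu(dx)$, the drift of $\Phi$ is at most $CI_sq_s$ in modulus. The density of $\langle\Phi,\bar\Phi\rangle$ is at most $CI_sq_s^2$. By \eqref{eq:I} and the BDG and Minkowski inequalities,
\begin{equation}\label{eq:forcing}
\|\Phi_r^*\|_{L^p}\le C_p\int_0^r\frac\mu{\eta_s}\|q_s\|_{L^p}\,ds+C_p\Bigl(\int_0^r\frac\mu{\eta_s}\|q_s\|_{L^p}^2\,ds\Bigr)^{1/2}.
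\end{equation}
The deterministic bound on $q_s$ gives $\|\Phi_r^*\|_{L^p}\le C_p/\eta_r$ for all $r$.

This alone would lose a factor $\log(1/t)$ in \eqref{eq:gronwall}, so we improve it when $\sigma\ge2|y|$. In this range, \eqref{eq:char} and $\Re y\ge0$ give
\[ \log\frac{|z_s|}{es}\ge\frac{\sigma^2}2-|y|^2\ge\frac{\sigma^2}4 . \]
By Lemma \ref{lem:top}, outside an event of probability $C\exp(-c\sigma^2t^{-2/3})$ we have $x_1(s)\le|z_s|e^{-\sigma^2/8}$, and hence $q_s\le C\sigma^{-2}$. On that event we use $q_s\le C/(\sigma\Im y)\le C/(\sigma t^{1/3})$. Thus
\[ \|q_s\|_{L^p}\le\frac C{\sigma^2}+\frac C{\sigma t^{1/3}}\exp\bigl(-c\sigma^2t^{-2/3}/p\bigr)\le\frac{C_p}{\sigma^2}. \]
Since $\mu\,ds/\eta_s\le|d\sigma|/\sigma$, inequality \eqref{eq:forcing} gives $\|\Phi_s^*\|_{L^p}\le C_p\sigma^{-2}$ whenever $\sigma\ge2|y|$.

Combining the two bounds,
\[ \|\Xi\|_{L^p}\le C_p\Bigl(1+\int_0^{2|y|}\frac{\Im y\,d\sigma}{\eta_t+\sigma\Im y}+\int_{2|y|}^1\frac{\Im y\,d\sigma}{\sigma^2}\Bigr)\le C_p\log(2+|w|), \]
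because $|y|^2/\eta_t\le C|w|$. By \eqref{eq:gronwall}, the probability in the statement is at most
\[ \P(\Xi\ge\ell)\le\bigl(C_p|w|^{-1/4}\log(2+|w|)\bigr)^p. \]
As $p$ is arbitrary, the proposition follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:airy}}
Put $s=t+\e^2u$, write $x_i(s)=es(1+\e\zeta_i^t(u))$, and define the Nevanlinna functions
\[ \Psi_u^t(w):=\e\Bigl(g_s\bigl(es(1+\e w)\bigr)+\frac1s\Bigr)=\frac\e s+\sum_i\frac{1+\e\zeta_i^t(u)}{\zeta_i^t(u)-w}. \]
The curves in the theorem are $\e^{-1}\log(1+\e\zeta_i^t)$, so it suffices to prove the convergence for the $\zeta_i^t$.

\smallskip
\textbf{Step 1: tightness.} Let $\nabla=(1+\e w)\partial_w$, and let $\nabla'$ be the same operator in $w'$. By \eqref{eq:burgers}, the drift and bracket density of $\Psi=\Psi^t_u$ in the time $u$ are
\begin{equation}\label{eq:rescaled}
\Psi\nabla\Psi+\frac b2(\nabla^2+\e\nabla)\Psi-\frac{\e^3}{s^2}\qquad\text{and}\qquad\frac1\theta\,\nabla\nabla'\,\frac{(1+\e w)\Psi(w)-(1+\e w')\Psi(w')}{w-w'} .
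\end{equation}

Fix $w\in\cW$ and $u_0\in\R$. Apply Proposition \ref{prop:locallaw} with terminal time $t'=t+\e^2u_0$, so that $\sigma=1-s/t'$. For $u$ in a compact subset of $(-\infty,u_0]$, put $v_u=\sqrt w+(u_0-u)/2$. Then, using \eqref{eq:char},
\[ y+\sigma=\sqrt{2\e}\,(v_u+o(1)),\qquad\log\frac{z_s}{es}=\frac{(y+\sigma)^2}2+O(\e^{3/2}),\qquad m+\frac1s=\frac{y+\sigma+O(\e)}{t'} . \]
So, with probability at least $1-C_p|w|^{-p}-o(1)$,
\begin{equation}\label{eq:alongchar}
\bigl|\Psi_u^t(v_u^2+o(1))-v_u\bigr|\le\frac{|w|^{1/4}}{\Im w}+o(1)
\end{equation}
uniformly for these $u$. The points $v_u^2$ lie in a compact subset of $\HH$.

Taking $|w|$ large and using \eqref{eq:harnack}, we see that $\sup_{|u|\le R}|\Psi_u^t(\bi)|$ is tight for every $R$. As long as $|\Psi_u^t(\bi)|$ is bounded, the coefficients \eqref{eq:rescaled} are locally bounded. Hence $\Psi^t$ is tight as a continuous process with values in the holomorphic functions on $\HH$. By Lemma \ref{lem:top}, $\max(\zeta_1^t(0),0)$ is also tight.

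Pass to a subsequence along which both converge, almost surely by Skorokhod's theorem. Call the limiting process $\Psi_u$. If $u_t\to u$, the measures $\sum_i(1+\e\zeta_i^t(u_t))\delta_{\zeta_i^t(u_t)}$ converge vaguely to the measure of $\Psi_u$. So do the counting measures of the $\zeta_i^t(u_t)$. Thus every $\Psi_u$ is particle-generated. From \eqref{eq:alongchar} with $u=u_0$, and from Lemma \ref{lem:top}, we get
\begin{equation}\label{eq:pointwise}
\P\Bigl(|\Psi_u(w)-\sqrt w|>\frac{|w|^{1/4}}{\Im w}\Bigr)\le C_p|w|^{-p},\qquad\P(\Psi_u\text{ has a pole above }r)\le Ce^{-cr}
\end{equation}
for all $u\in\R$, $w\in\cW$ and $r>0$.

\smallskip
\textbf{Step 2: condition (ii).} We have $b/2=(2-\beta)/2\beta$ and $\e^3/s^2\to1/2$. So the coefficients \eqref{eq:rescaled} converge to those in Theorem \ref{thm:HZ}. Limits in law of continuous local martingales are local martingales \cite[Proposition IX.1.17]{JS}. Applying this to the martingale parts and to their compensated products gives (ii) with local martingales.

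By \eqref{eq:harnack}, $|\Psi_u(\bi)|\le r|\Psi_u(\bi r)|$ for $r\geq1$. Hence \eqref{eq:pointwise} gives $\P(|\Psi_u(\bi)|>2r^{3/2})\le C_pr^{-p}$, uniformly in $u$. The brackets are therefore integrable on bounded time intervals, and the local martingales are martingales.

\smallskip
\textbf{Step 3: condition (i).} Fix $u$, and let $r\ge2$. Choose a net in $\cW$ which has $O(R^4)$ points of modulus at most $R$, and which comes within distance $1/|w|$ of every $w\in\cW$. Apply \eqref{eq:pointwise} with $p=5$. With probability at least $1-C/r$, all poles of $\Psi_u$ are at most $r$, and $|\Psi_u(w)-\sqrt w|\le|w|^{1/4}/\Im w$ at every net point with $|w|\ge r$. We work on this event. Below, $C_r$ denotes deterministic constants.

By \eqref{eq:harnack}, within distance $1$ of such a net point in $\cW$ we have $|\Psi_u|\le C|w|^{1/2}$ and $|\Psi_u'|\le C|w|^{1/2}/\Im w$. Also by \eqref{eq:harnack}, $|\Psi_u|\le C_r$ on $\{\Im w\ge1,\ |w|\le2r\}$. Consequently
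\begin{equation}\label{eq:left}
|\Psi_u(w)-\sqrt w|\le C_r|w|^{1/4}/\Im w\qquad\text{for all }w\in\cW .
\end{equation}

Next consider the region $\{\Re w\ge0,\ |w|\ge2r\}$. There $\Psi_u$ is holomorphic, and \eqref{eq:nev} gives $|\Psi_u(w)|\le C|w|\,|\Psi_u(\bi)|\le C_r|w|$. By \eqref{eq:left} and reflection, the function $w^{3/4}(\Psi_u(w)-\sqrt w)$ is bounded by $C_r$ on the boundary of this region. It has polynomial growth, so the Phragm\'en--Lindel\"of principle bounds it by $C_r$ throughout.

Finally, $|w|^{1/4}\le C(\Im\sqrt w)^{1/2}$ on $\cW$, and on all of $\HH$,
\[ \frac{(\Im\sqrt w)^{1/2}}{\Im w}=\frac1{2\Re\sqrt w\,(\Im\sqrt w)^{1/2}}\ge\frac12|w|^{-3/4}. \]
So the bound in \eqref{eq:airylike} holds with constant $C_r$ whenever $\Im w\ge1$. Thus $\Psi_u$ is $C_r$-Airy-like with probability at least $1-C/r$, uniformly in $u$. This is condition (i).

\smallskip
\textbf{Step 4: the curves.} By Theorem \ref{thm:HZ}, the poles $\mathcal A_1(u)\ge\mathcal A_2(u)\ge\cdots$ of $\Psi_u$ form the Airy$_\beta$ line ensemble. It remains to exclude particles escaping to $+\infty$.

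Fix $R$. Choose a random level $a$ above $\sup_{|u|\le R}\mathcal A_1(u)$ and above all the values $\zeta_1^t(0)$ along our subsequence. By the vague convergence in Step 1, for small $t$ no particle visits $[a,a+1]$ during $|u|\le R$. The paths are continuous, so all particles stay below $a$ during this interval. Vague convergence then gives $\zeta_i^t(u_t)\to\mathcal A_i(u)$ whenever $u_t\to u$ in $[-R,R]$. This is uniform convergence. The law of the limit does not depend on the subsequence, which completes the proof. \qed

\begin{thebibliography}{LDNR}

\bibitem[AH]{AH} A.~Adhikari and J.~Huang, \emph{Dyson Brownian motion for general $\beta$ and potential at the edge}, Probab. Theory Related Fields \textbf{178} (2020), 893--950.

\bibitem[Ahn1]{Ahn1} A.~Ahn, \emph{Fluctuations of $\beta$-Jacobi product processes}, Probab. Theory Related Fields \textbf{183} (2022), 57--123. Numbering refers to arXiv:1910.00743.

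\bibitem[Ahn2]{Ahn2} A.~Ahn, \emph{Extremal singular values of random matrix products and Brownian motion on $\mathrm{GL}(N,\C)$}, arXiv:2201.11809.

\bibitem[ABK]{ABK} G.~Akemann, Z.~Burda and M.~Kieburg, \emph{From integrable to chaotic systems: universal local statistics of Lyapunov exponents}, EPL \textbf{126} (2019), 40001.

\bibitem[AM]{AM} T.~Assiotis and Z.~S.~Mirsajjadi, \emph{$\mathrm{GL}_N(\C)$ Brownian motion and stochastic PDE on entire functions}, arXiv:2605.06429.

\bibitem[BO]{BO} A.~Borodin and G.~Olshanski, \emph{Markov dynamics on the Thoma cone: a model of time-dependent determinantal processes with infinitely many particles}, arXiv:1303.2794.

\bibitem[EK]{EK} S.~N.~Ethier and T.~G.~Kurtz, \emph{Markov Processes: Characterization and Convergence}, Wiley, 1986.

\bibitem[GXZ]{GXZ} V.~Gorin, J.~Xu and L.~Zhang, \emph{Airy$_\beta$ line ensemble and its Laplace transform}, arXiv:2411.10829.

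\bibitem[HN]{HN} B.~Hanin and M.~Nica, \emph{Products of many large random matrices and gradients in deep neural networks}, Comm. Math. Phys. \textbf{376} (2020), 287--322.

\bibitem[HP]{HP} B.~Hanin and G.~Paouris, \emph{Non-asymptotic results for singular values of Gaussian matrix products}, Geom. Funct. Anal. \textbf{31} (2021), 268--324.

\bibitem[HL]{HL} J.~Huang and B.~Landon, \emph{Rigidity and a mesoscopic central limit theorem for Dyson Brownian motion for general $\beta$ and potentials}, Probab. Theory Related Fields \textbf{175} (2019), 209--253.

\bibitem[HZ]{HZ} J.~Huang and L.~Zhang, \emph{A convergence framework for Airy$_\beta$ line ensemble via pole evolution}, Adv. Math. \textbf{498} (2026), 111028; arXiv:2411.10586.

\bibitem[JS]{JS} J.~Jacod and A.~N.~Shiryaev, \emph{Limit Theorems for Stochastic Processes}, 2nd ed., Springer, 2003.

\bibitem[LY]{LY} J.~O.~Lee and J.~Yin, \emph{A necessary and sufficient condition for edge universality of Wigner matrices}, Duke Math. J. \textbf{163} (2014), 117--173.

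\bibitem[LDNR]{LDNR} M.~Li, J.~de Dios Pont, M.~Nica and D.~M.~Roy, \emph{Geometric Dyson Brownian motions and the free log-normal limit for a non-square Gaussian matrix product}, arXiv:2606.30831.

\bibitem[LWW]{LWW} D.-Z.~Liu, D.~Wang and Y.~Wang, \emph{Lyapunov exponent, universality and phase transition for products of random matrices}, arXiv:1810.00433.

\bibitem[LZ]{LZ} D.-Z.~Liu and G.~Zou, \emph{GOE edge universality for products of real Ginibre matrices}, arXiv:2612.38259.

\bibitem[Mec]{Mec} E.~S.~Meckes, \emph{The Random Matrix Theory of the Classical Compact Groups}, Cambridge University Press, 2019.

\bibitem[Sta]{Sta} R.~P.~Stanley, \emph{Some combinatorial properties of Jack symmetric functions}, Adv. Math. \textbf{77} (1989), 76--115.

\end{thebibliography}

\end{document}
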